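\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dbl}[1]{[\![#1]\!]}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\title{A classical FPRAS for sign-free Hubbard models\\ at every temperature and coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a fully polynomial randomized approximation scheme (FPRAS) for the partition function of the attractive Hubbard model on any graph, and of the half-filled repulsive Hubbard model on any bipartite graph. It applies more generally to a class of reflection-positive Majorana Hamiltonians. The algorithm is classical and runs in time polynomial in the system size, the inverse temperature, and the coupling strengths. It therefore also estimates ground energies to inverse-polynomial accuracy. The proof applies a two-copy comparison, resembling the one for perfect matchings due to OpenAI and simplified by Liu and Meng, to weights that are squared Pfaffians. For such weights, two copies can be exchanged only at the level of amplitudes. We obtain a variance bound by performing the exchange in a product basis in which the two distributions being compared coincide.
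\end{abstract}

\section{Introduction}\label{sec:intro}
The Hubbard model describes fermions that hop along the edges of a graph and interact when two of them occupy the same vertex. Without the interaction, its partition function is a determinant. With it, estimating the ground energy is QMA-hard, as shown by Schuch and Verstraete~\cite{SV} with local magnetic fields and by O'Gorman, Irani, Whitfield, and Fefferman~\cite{OIWF} on general graphs at fixed particle number. Two central cases lie between these extremes: the attractive model, and the repulsive model at half filling on a bipartite graph. Their partition functions are sums of nonnegative terms, and they have been simulated by determinant Monte Carlo for four decades~\cite{BSS,Hirsch}. Can they be approximated in randomized polynomial time at every temperature and coupling?

The nonnegativity comes from a symmetry between two species of fermions, which Lieb~\cite{Lieb} exploited as reflection positivity. Huffman and Chandrasekharan~\cite{HC} and Li, Jiang, and Yao~\cite{LJY} found nonnegative expansions for spinless fermions. Wei, Wu, Li, Zhang, and Xiang~\cite{WWLZX} placed these examples in a common framework of Majorana positivity. Such expansions are sampled in practice by inserting and removing interaction vertices~\cite{RSL,BPST}. Nonnegativity alone, however, gives no bound on the mixing time. The classical antiferromagnetic Ising model also has nonnegative weights, and it is NP-hard to approximate.

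The polynomial-time guarantees that we know for interacting fermions are perturbative. For example, at fixed temperature and sufficiently weak coupling, Tong and Zhan~\cite{TZ} give a quantum Gibbs sampler and Chen et al.~\cite{Cumulant} give a classical algorithm for the free energy. More is known for spins. Bravyi and Gosset~\cite{BG} treat a class of ferromagnets at all temperatures by counting matchings. Lee--Yang methods have recently given quantum algorithms for the bipartite Heisenberg antiferromagnet and related models~\cite{RT,BGLW}. See~\cite{Hofgard} for further references on these methods, including a fermionic Lee--Yang theorem.

Approximate counting has also advanced. Jerrum and Sinclair~\cite{JS} showed how to count all matchings of a graph. Alimohammadi, Anari, Shiragur, and Vuong~\cite{AASV} proved rapid mixing for single determinantal processes with nonsymmetric kernels. In 2026, OpenAI~\cite{OpenAI} obtained an FPRAS for perfect matchings in general graphs, and Liu and Meng~\cite{LM} simplified its proof. An FPRAS for common bases of two matroids was given by OpenAI~\cite{OpenAIbases} and by Chen and Liu~\cite{CL}. We use a comparison argument resembling that of~\cite{OpenAI,LM} to answer the question above.

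Let $\gamma_1,\ldots,\gamma_{2N}$ be Majorana operators on the Fock space $\mathcal F$ of $N$ modes. They are Hermitian and satisfy $\gamma_p\gamma_q+\gamma_q\gamma_p=2\delta_{pq}$. A \emph{linear form} is a complex linear combination of them, such as a creation or annihilation operator. A bar denotes entrywise complex conjugation in the occupation basis. We consider Hermitian operators on $\mathcal F\otimes\mathcal F$ of the form
\begin{equation}\label{eq:H}
 H=K\otimes I+I\otimes\overline K-\sum_{a=1}^r u_a\,V_a\otimes\overline{V_a},
 \qquad K=\frac i4\sum_{p,q}h_{pq}\gamma_p\gamma_q .
\end{equation}
Here $h$ is real and antisymmetric, $u_a\ge0$, and each $V_a$ is a product of one or two linear forms, each of operator norm at most one. All coefficients have rational real and imaginary parts. Put $J=\sum_{p,q}|h_{pq}|+\sum_au_a$ and $Z_\beta=\tr e^{-\beta H}$.

\begin{theorem}\label{thm:main}
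Given $H$ as in~\eqref{eq:H} and rationals $\beta>0$ and $0<\varepsilon,\delta<1$, a classical randomized algorithm computes a rational $\widehat Z$ with
\[
 \Pp\bigl[(1-\varepsilon)Z_\beta\le\widehat Z\le(1+\varepsilon)Z_\beta\bigr]\ge1-\delta .
\]
Every execution uses a number of bit operations polynomial in the input length, $\beta J$, $\varepsilon^{-1}$, and $\log(1/\delta)$.
\end{theorem}

The Hubbard Hamiltonian with Hermitian hopping matrices $t^\up,t^\dn$ is
\begin{equation}\label{eq:hubbard}
 \sum_{j,l}\bigl(t^\up_{jl}c^\dagger_{j\up}c_{l\up}+t^\dn_{jl}c^\dagger_{j\dn}c_{l\dn}\bigr)
 +\sum_jU_j\bigl(n_{j\up}-\tfrac12\bigr)\bigl(n_{j\dn}-\tfrac12\bigr),
 \qquad n_{j\sigma}=c^\dagger_{j\sigma}c_{j\sigma}.
\end{equation}

\begin{corollary}\label{cor:models}
Theorem~\ref{thm:main} applies to the following models, with $J$ replaced by the sum of the absolute values of their coefficients.
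\begin{enumerate}[label=\textup{(\roman*)},itemsep=1pt]
\item The attractive model: \eqref{eq:hubbard} with $U_j\le0$ and $t^\dn=\overline{t^\up}$, on any graph and with arbitrary on-site potentials.
\item The half-filled repulsive model: \eqref{eq:hubbard} with $U_j\ge0$ and $t^\dn=t^\up$ supported on the edges of a bipartite graph, with arbitrary magnetic flux.
\item Half-filled spinless fermions on a bipartite graph, with $t_{jl}$ real and $U_{jl}\ge0$:
\[
 \sum_{\text{edges }jl}\Bigl(t_{jl}(c_j^\dagger c_l+c_l^\dagger c_j)+U_{jl}(n_j-\tfrac12)(n_l-\tfrac12)\Bigr).
\]
\end{enumerate}
For these models and for every $H$ in~\eqref{eq:H}, the ground energy can be estimated to additive error $\varepsilon$ in randomized time polynomial in the input length, $J$, and $\varepsilon^{-1}$. In case \textup{(i)}, the same holds for the least energy with exactly $k$ fermions of each spin, for any given $k$.
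\end{corollary}

In cases (i) and (ii), the expansion used below consists of squared determinants. It is a weighted sum over common bases of a linear matroid and a partition matroid. Weighted forms of the algorithms in~\cite{OpenAIbases,CL} should therefore give a second route to these two partition functions, although we have not seen this consequence drawn. For (iii) and for~\eqref{eq:H} in general, the expansion is instead a parity problem, the non-bipartite counterpart of matroid intersection. We do not treat the doped repulsive model, or models whose positivity rests on Kramers degeneracy.

To describe the proof, divide imaginary time into short steps and expand in the interaction. Each interaction vertex inserts a pair of linear forms into a free-fermion trace. By Wick's theorem the trace is a Pfaffian, and the second species contributes its complex conjugate. Thus $Z_\beta$ is approximated by a sum of squared Pfaffians over index sets that are unions of prescribed pairs. In the spirit of the completion in~\cite{OpenAI,LM}, we give a small positive weight to sets that break some pairs. H\"older's inequality shows that this barely changes the sum. The main task is to sample from the completed weights.

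Liu and Meng compare two copies of a matching distribution. They exchange edges along alternating cycles and use the second copy as a \emph{guide} that accounts for the weight. They split a cycle into nested pieces and compare each piece directly with the original pair, so that losses do not multiply with depth. The remaining errors are centered before they are summed~\cite[Sections 2.2--2.4]{LM}. Our argument has a similar outline, but one of these ingredients is missing. A squared Pfaffian contains interference between many matchings, and we have no weight-preserving exchange of configurations. The exchange survives only as a signed identity between amplitudes.

We also use different pieces. To compare two conditional distributions, we rotate the basis of one coordinate at a time, so that every branch has the same probability under both. This bisection is related to the localization method of Lov\'asz and Simonovits~\cite{LS} and to the adaptive local measurements of Walgate, Short, Hardy, and Vedral~\cite{WSHV}. The resulting basis functions are products, and for a product all internal terms of the signed exchange cancel. Each basis function is then compared directly with the original two amplitudes. After centering, Parseval's identity sums the errors with no loss from the depth of the bisection. We do not need the weight hierarchy or the replication of~\cite{OpenAI,LM}, and we use none of their theorems as a black box.

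Section~\ref{sec:comparison} proves the comparison, and Section~\ref{sec:sampling} derives a sampler from it. Section~\ref{sec:completion} reduces $Z_\beta$ to a completed Pfaffian sum. Section~\ref{sec:counting} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:models}. Appendix~\ref{app:precision} deals with rounding.

\section{A two-copy comparison}\label{sec:comparison}
We identify subsets of $[n]$ with vectors in $\{0,1\}^n$, and write $x+j$ for $x$ with coordinate $j$ flipped. A vector is even or odd according to its size $|x|$. For a complex skew-symmetric $n\times n$ matrix $A$, let $\psi_A(x)$ be the Pfaffian of the principal submatrix $A_x$. It equals one for $x=\varnothing$ and zero for odd $x$. Put $F_A(x)=|\psi_A(x)|^2=|\det A_x|$.

Two such matrices define
\begin{equation}\label{eq:weights}
 w(x)=F_A(x)F_B(x),\qquad Z(A,B)=\sum_xw(x),\qquad \pi(x)=w(x)/Z(A,B).
\end{equation}
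For $Q\ge1$, call $B$ \emph{$Q$-smooth} if $F_B(x)\le QF_B(x')$ whenever $x,x'$ are even and differ in at most two coordinates. For $f:\{0,1\}^n\to\mathbb R$ and odd $v$, define
\[
 \cD_v(f)=\min_{c\in\mathbb R}\sum_{j=1}^nw(v+j)\bigl[f(v+j)-c\bigr]^2,
 \qquad \cD(f)=\sum_{v\text{ odd}}\cD_v(f).
\]

\begin{theorem}\label{thm:poincare}
If $B$ is $Q$-smooth, then for every $A$ and every $f$,
\[
 Z(A,B)\Var_\pi(f)\le2n^2Q^2\,\cD(f).
\]
\end{theorem}

No condition is placed on $A$, so $w$ may have zeros and arbitrarily large ratios. We first give the exchange identity and the bases in which we use it. We then bound the difference of two conditional means and sum these bounds over the coordinates.

\subsection{The exchange identity}
The following identity is classical, see~\cite{Wenzel,Knuth}. It is the signed version of the exchange along an alternating path in~\cite[proof of Lemma 4.1]{LM}.

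\begin{lemma}\label{lem:exchange}
For $X,Y\in\{0,1\}^n$, let $\epsilon_j=(-1)^{|\{i<j:\,X_i\ne Y_i\}|}$. Then $\Psi=\psi_A$ satisfies
\begin{equation}\label{eq:exchange}
 \sum_{j:\,X_j\ne Y_j}\epsilon_j\,\Psi(X+j)\Psi(Y+j)=0 .
\end{equation}
\end{lemma}
\begin{proof}
In the exterior algebra on $\theta_1,\ldots,\theta_n$, let $\theta_x$ be the increasing product of the generators in $x$. Then
$\psi=\exp\bigl(\sum_{i<j}A_{ij}\theta_i\theta_j\bigr)=\sum_x\psi_A(x)\theta_x$.
Its left derivatives are $\partial_j\psi=\sum_lA_{jl}\theta_l\psi$. In the ordinary tensor product, skew-symmetry gives
\[
 \sum_j\bigl(\theta_j\psi\otimes\partial_j\psi+\partial_j\psi\otimes\theta_j\psi\bigr)
 =\sum_{j,l}(A_{jl}+A_{lj})\,\theta_j\psi\otimes\theta_l\psi=0 .
\]
The coefficient of $\theta_X$ in $\theta_j\psi$ is $(-1)^{X_1+\cdots+X_{j-1}}\psi_A(X+j)$ if $X_j=1$, and zero otherwise. The same holds for $\partial_j\psi$ with the condition $X_j=0$. Extracting the coefficient of $\theta_X\otimes\theta_Y$ gives~\eqref{eq:exchange}.
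\end{proof}

Fixing some coordinates of $\Psi$ preserves~\eqref{eq:exchange}, since these coordinates never differ between $X$ and $Y$.

\subsection{Balanced product bases}
A \emph{product function} on $\{0,1\}^k$ has the form $\omega(y)=\prod_e\omega_e(y_e)$ with real factors. For $p:\{0,1\}^k\to\mathbb C$, write $\omega[p]=\sum_y\omega(y)p(y)$ and $\norm p^2=\sum_y|p(y)|^2$.

\begin{lemma}\label{lem:basis}
If $\norm p=\norm{p'}$, then $\mathbb R^{\{0,1\}^k}$ has an orthonormal basis of product functions $\omega$ such that $|\omega[p]|=|\omega[p']|$ for every basis element.
\end{lemma}
\begin{proof}
The case $k=0$ is immediate. For $k\ge1$, put
$p_\vartheta=\cos\vartheta\;p(0,\cdot)+\sin\vartheta\;p(1,\cdot)$,
and define $p'_\vartheta$ in the same way. We have $\norm{p_\vartheta}^2+\norm{p_{\vartheta+\pi/2}}^2=\norm p^2$. Hence the continuous function $d(\vartheta)=\norm{p_\vartheta}^2-\norm{p'_\vartheta}^2$ satisfies $d(\vartheta+\pi/2)=-d(\vartheta)$. It therefore vanishes at some $\vartheta$, and also at $\vartheta+\pi/2$.

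Apply induction separately to $(p_\vartheta,p'_\vartheta)$ and to $(p_{\vartheta+\pi/2},p'_{\vartheta+\pi/2})$. Multiply the first basis by the function $(\cos\vartheta,\sin\vartheta)$ of $y_1$, and the second by $(-\sin\vartheta,\cos\vartheta)$. Together they form the required basis.
\end{proof}

The basis is used only in the analysis and is never computed.

\subsection{Cancellation and centering}
Group the coordinates of $\{0,1\}^{2k+2}$ into consecutive pairs numbered $0,\ldots,k$. For $y\in\{0,1\}^k$, put
\[
 \hat y=(y_1,y_1,\ldots,y_k,y_k),\qquad X_y=(1,0,\hat y),\qquad Y_y=(0,1,\hat y).
\]
Let $\Psi$ be a complex function and $\Phi$ a real function on $\{0,1\}^{2k+2}$. For $s\in\{0,1\}$, define
\[
 p_s(y)=\Psi(s,s,\hat y),\qquad q_s(y)=\Phi(s,s,\hat y)\,p_s(y),\qquad Z_s=\norm{p_s}^2 .
\]
When $Z_s>0$, let $m_s=Z_s^{-1}\sum_yq_s(y)\overline{p_s(y)}$. This is the mean of $\Phi(s,s,\hat y)$ under the weights $|p_s(y)|^2$.

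\begin{lemma}\label{lem:transport}
Suppose that $\Psi$ satisfies~\eqref{eq:exchange} and $Z_0Z_1>0$. For all real numbers $c_y$,
\[
 Z_0Z_1(m_0-m_1)^2\le\mathsf L\,\mathsf G,
\]
where, with $j$ ranging over all $2k+2$ coordinates,
\[
 \mathsf L=\sum_{y,j}|\Psi(X_y+j)|^2\bigl[\Phi(X_y+j)-c_y\bigr]^2,
 \qquad \mathsf G=\sum_{y,j}|\Psi(Y_y+j)|^2 .
\]
\end{lemma}

The factor $\mathsf L$ measures local changes of $\Phi$ in the first copy. The factor $\mathsf G$ is the total weight of the guide.

\begin{proof}
Insert $\Phi$ into the first copy in~\eqref{eq:exchange}, and set
\begin{equation}\label{eq:D}
 D(y,y')=\sum_{j:\,(X_y)_j\ne(Y_{y'})_j}\epsilon_j\,\Phi(X_y+j)\,\Psi(X_y+j)\,\Psi(Y_{y'}+j).
\end{equation}
The vectors $X_y$ and $Y_{y'}$ differ exactly on pair $0$ and on the pairs $e$ with $y_e\ne y'_e$. Thus $\epsilon_j=1$ on the first coordinate of a pair and $\epsilon_j=-1$ on the second. For a product function $\omega$, we evaluate
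$D_\omega=\sum_{y,y'}\omega(y)\omega(y')D(y,y')$ in two ways.

\emph{Cancellation.} Pair $0$ contributes $q_0(y)p_1(y')-q_1(y)p_0(y')$ to~\eqref{eq:D}. Consider a pair $e\ge1$ with coordinates $j,j+1$ and $y_e\ne y'_e$. Obtain $(\tilde y,\tilde y')$ from $(y,y')$ by exchanging the $e$th entries. Then
\[
 X_{\tilde y}+(j+1)=X_y+j,\qquad Y_{\tilde y'}+(j+1)=Y_{y'}+j,\qquad
 \omega(\tilde y)\omega(\tilde y')=\omega(y)\omega(y').
\]
The term indexed by $(y,y',j)$ therefore cancels the term indexed by $(\tilde y,\tilde y',j+1)$. This matches all terms from the pairs $e\ge1$, leaving
\begin{equation}\label{eq:cancel}
 D_\omega=\omega[q_0]\,\omega[p_1]-\omega[q_1]\,\omega[p_0].
\end{equation}

\emph{Centering.} By~\eqref{eq:exchange}, replacing $\Phi(X_y+j)$ with $\Phi(X_y+j)-c_y$ does not change~\eqref{eq:D}. Put
\[
 g_j(y)=\bigl[\Phi(X_y+j)-c_y\bigr]\Psi(X_y+j),\qquad g'_j(y')=\Psi(Y_{y'}+j).
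\]
For $j$ in a pair $e\ge1$ and $s\in\{0,1\}$, let $g_{j,s}$ be $g_j$ times the indicator of $y_e=s$. Let $g'_{j,s}$ be $g'_j$ times the indicator of $y'_e=1-s$. Let $\iota$ range over these labels $(j,s)$ and the two coordinates of pair $0$. Then
\[
 D(y,y')=\sum_\iota\pm g_\iota(y)\,g'_\iota(y'),\qquad
 \sum_\iota\norm{g_\iota}^2=\mathsf L,\qquad \sum_\iota\norm{g'_\iota}^2=\mathsf G,
\]
where each sign depends only on $\iota$. For any orthonormal basis of product functions, Cauchy--Schwarz and Parseval's identity give
\begin{equation}\label{eq:center}
 \sum_\omega|D_\omega|\le\sum_\iota\sum_\omega|\omega[g_\iota]|\,|\omega[g'_\iota]|
 \le\sum_\iota\norm{g_\iota}\norm{g'_\iota}\le\sqrt{\mathsf L\,\mathsf G}.
\end{equation}

Now choose the basis by applying Lemma~\ref{lem:basis} to $p_0/\sqrt{Z_0}$ and $p_1/\sqrt{Z_1}$. Thus
\[
 \nu(\omega):=|\omega[p_0]|^2/Z_0=|\omega[p_1]|^2/Z_1 .
\]
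By Parseval's identity,
\[
 m_s=\frac1{Z_s}\sum_\omega\omega[q_s]\,\overline{\omega[p_s]}
 =\sum_{\nu(\omega)>0}\nu(\omega)\frac{\omega[q_s]}{\omega[p_s]}.
\]
The weights $\nu(\omega)$ are the same for both values of $s$, so~\eqref{eq:cancel} yields
\[
 m_0-m_1=\sum_{\nu(\omega)>0}\frac{\nu(\omega)}{\omega[p_0]\,\omega[p_1]}\,D_\omega .
\]
Every coefficient of $D_\omega$ in this sum has absolute value $(Z_0Z_1)^{-1/2}$. The lemma follows from~\eqref{eq:center}.
\end{proof}

\subsection{Weight comparisons and the variance bound}
Let $C$ be the skew-symmetric $2n\times2n$ matrix that places $A$ on the odd indices and $B$ on the even indices, with zeros elsewhere. Write its index vectors as $(x;x')=(x_1,x'_1,\ldots,x_n,x'_n)$. Determinants of $C$ factor, so
\[
 |\psi_C(x;x')|^2=F_A(x)F_B(x').
\]

Fix $i\in[n]$ and a prefix $\sigma\in\{0,1\}^{i-1}$. Let $\Psi$ be $\psi_C$ with its first $2(i-1)$ coordinates fixed to $\hat\sigma$, and let $\Phi(x;x')=f(x)$. For $y\in\{0,1\}^{n-i}$, put $x^s=(\sigma,s,y)$. In Lemma~\ref{lem:transport}, $X_y$ corresponds to $(x^1;x^0)$ and $Y_y$ to $(x^0;x^1)$. Moreover, $Z_s$ is the total $w$-weight of the vectors with prefix $(\sigma,s)$, and $m_s$ is the conditional mean of $f$ given this prefix. Suppose that $Z_0Z_1>0$.

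We first bound $\mathsf L$. If $x^1$ is even, then $F_B(x^0)=0$, so only flips in the second component of $X_y$ have nonzero weight. These flips do not change $\Phi$, and $c_y=f(x^1)$ makes their contribution zero. If $x^1$ is odd, only flips in the first component have nonzero weight. The even vectors $x^0$ and $x^1+j$ differ in at most two coordinates, so
\[
 F_A(x^1+j)F_B(x^0)\le Q\,w(x^1+j).
\]
Taking $c_y$ to be a minimizer in the definition of $\cD_{x^1}(f)$ gives
\begin{equation}\label{eq:Lbound}
 \mathsf L\le Q\sum_{y:\,x^1\text{ odd}}\cD_{x^1}(f).
\end{equation}

The terms of $\mathsf G$ satisfy, for $i\le j\le n$,
\[
 F_A(x^0+j)F_B(x^1)\le Q\,w(x^0+j),\qquad F_A(x^0)F_B(x^1+j)\le Q\,w(x^0).
\]
Indeed, in each inequality either the left side vanishes or smoothness applies. For fixed $j$, each of the maps $y\mapsto x^0+j$ and $y\mapsto x^0$ is an injection into the vectors with prefix $\sigma$. Hence
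\begin{equation}\label{eq:Gbound}
 \mathsf G\le2nQ\,(Z_0+Z_1).
\end{equation}

Reveal the coordinates of $x\sim\pi$ in order. Orthogonality of the martingale increments of $f$ gives
\[
 Z(A,B)\Var_\pi(f)=\sum_{i=1}^n\sum_\sigma\frac{Z_0Z_1}{Z_0+Z_1}(m_0-m_1)^2,
\]
where prefixes with $Z_0Z_1=0$ are omitted. By Lemma~\ref{lem:transport}, \eqref{eq:Lbound}, and~\eqref{eq:Gbound}, each summand is at most $2nQ^2\sum_y\cD_{x^1}(f)$, with $x^1$ odd. For fixed $i$, the vector $x^1$ determines $(\sigma,y)$. The sum over $\sigma$ is therefore at most $2nQ^2\cD(f)$. Summing over $i$ proves Theorem~\ref{thm:poincare}.\hfill$\square$

\section{A two-flip sampler}\label{sec:sampling}
Theorem~\ref{thm:poincare} bounds the gap of the following chain $P$ on the support of $\pi$. From $x$, choose $i\in[n]$ uniformly and put $v=x+i$. Then move to $v+j$ with probability $w(v+j)/W(v)$, where $W(v)=\sum_lw(v+l)$.

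For the next statement and Section~\ref{sec:anneal}, the entries of $A$ and $B$ have rational real and imaginary parts. Let $\alpha\ge1$ bound their absolute values. Then $w(\varnothing)=1$ and $w(x)\le(n\alpha)^{2|x|}$, so
\begin{equation}\label{eq:size}
 1\le Z(A,B)\le(1+n^2\alpha^2)^n .
\end{equation}

\begin{theorem}\label{thm:sampler}
Given $A$, a $Q$-smooth $B$, the number $Q$, and $0<\xi<1$, one can sample from a law within total variation distance $\xi$ of $\pi$. The bit running time is polynomial in the input length, $Q$, and $\log(1/\xi)$.
\end{theorem}
\begin{proof}
Write $Z=Z(A,B)$. We have
\[
 \pi(x)P(x,x')=\frac1{nZ}\sum_v\frac{w(x)w(x')}{W(v)},
\]
where $v$ ranges over the common neighbors of $x$ and $x'$ in the cube. This matrix is a sum of positive semidefinite matrices, so $P$ is reversible and has nonnegative spectrum. Its Dirichlet form is the expected conditional variance of $f(x)$ given $v$, which equals $\cD(f)/(nZ)$. By Theorem~\ref{thm:poincare}, its spectral gap is at least $1/(2n^3Q^2)$. Since $\pi(\varnothing)=1/Z$,
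\[
 \norm{P^s(\varnothing,\cdot)-\pi}_{\mathrm{TV}}\le\tfrac12\sqrt Z\,\exp\bigl(-s/(2n^3Q^2)\bigr).
\]
By~\eqref{eq:size}, polynomially many steps make this at most $\xi/2$. Appendix~\ref{app:precision} implements them with a further error of at most $\xi/2$.
\end{proof}

\section{Discretization and completion}\label{sec:completion}
We now express $Z_\beta$, up to a small relative error, in the form~\eqref{eq:weights}. We may assume $r\ge1$ by adding a term with $u_a=0$. Set
\begin{equation}\label{eq:parameters}
 M=\bigl\lceil16(2\beta J+1)^2/\varepsilon\bigr\rceil,\qquad \tau=\beta/M,\qquad
 n=2rM,\qquad z=\varepsilon/(32n).
\end{equation}
Here $M$ is the number of time steps, and $z$ will be the weight of a broken pair.

\subsection{The completed transfer operator}
For an operator $O$ on $\mathcal F$, write $\dbl O=O\otimes\overline O$. This map is multiplicative, with $\norm{\dbl O}=\norm O^2$ and $\tr\dbl O=|\tr O|^2$. Define two linear forms for each $a$ by
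\[
 (L_a,L'_a)=\begin{cases}
 \bigl(\sqrt{\tau u_a}\,\ell,\ \ell'\bigr),&V_a=\ell\ell',\\
 \bigl(\sqrt{\tau u_a/z}\,\ell,\ 0\bigr),&V_a=\ell.
 \end{cases}
\]
The completed interaction step and the transfer operator are
\begin{equation}\label{eq:transfer}
 R_a=I+\dbl{L_aL'_a}+z\dbl{L_a}+z\dbl{L'_a},\qquad
 T=\dbl{e^{-\tau K}}\,R_1\cdots R_r .
\end{equation}
Since $\tau u_a\le1$, in both cases $R_a=I+\tau u_a\dbl{V_a}+\Theta_a$ with $\norm{\Theta_a}\le2z$.

\begin{lemma}\label{lem:inflation}
$|\tr T^M-Z_\beta|\le\varepsilon Z_\beta/8$.
\end{lemma}
\begin{proof}
Put $H_0=K\otimes I+I\otimes\overline K$, so that $\dbl{e^{-\tau K}}=e^{-\tau H_0}$. Expand $e^{\tau H}T$ as a noncommutative series in the operators $\tau H$, $-\tau H_0$, $\tau u_a\dbl{V_a}$, and $\Theta_a$. Since $\norm{H_0}+\sum_au_a\le J$, the sum of their norms is
\[
 s\le2\tau J+2rz\le(2\beta J+1)/M\le1 .
\]
By~\eqref{eq:H}, the terms of degree one add up to $\sum_a\Theta_a$. The terms of higher degree have total norm at most $e^s-1-s\le s^2$. Hence $T=e^{-\tau H}(I+\Delta)$, where
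\[
 M\norm\Delta\le2rzM+Ms^2\le\varepsilon/32+\varepsilon/16<\varepsilon/10 .
\]

Expand $T^M$ according to which factors use $\Delta$. The term using none has trace $Z_\beta$. Because $H$ is Hermitian, $e^{-\tau H}$ has Schatten $M$-norm $Z_\beta^{1/M}$. H\"older's inequality therefore bounds the absolute trace of a term with $k$ factors $\Delta$ by $\norm\Delta^kZ_\beta$. The total error is at most
$\bigl((1+\norm\Delta)^M-1\bigr)Z_\beta\le(e^{\varepsilon/10}-1)Z_\beta\le\varepsilon Z_\beta/8$.
\end{proof}

\subsection{The Pfaffian sum}
Put $Z_K=\tr e^{-\beta K}$ and $\langle O\rangle=\tr(Oe^{-\beta K})/Z_K$. We use Wick's theorem at positive temperature~\cite{Gaudin}: for linear forms $\Lambda_1,\ldots,\Lambda_k$, the value $\langle\Lambda_1\cdots\Lambda_k\rangle$ is zero for odd $k$. For even $k$, it is the Pfaffian of the skew-symmetric matrix with entries $\langle\Lambda_i\Lambda_j\rangle$ for $i<j$.

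Number the $n$ occurrences of $L_a,L'_a$ in $T^M$ from left to right. They form $n/2$ consecutive pairs. For $x\in\{0,1\}^n$, let $\kappa(x)$ count the pairs whose two bits differ. Expanding~\eqref{eq:transfer} gives
\begin{equation}\label{eq:expansion}
 T^M=\sum_xz^{\kappa(x)}\dbl{O_x},\qquad
 O_x=\prod_{t=1}^M\Bigl(e^{-\tau K}\prod_{a=1}^rL_a^{x_{t,a}}(L'_a)^{x'_{t,a}}\Bigr),
\end{equation}
where $(x_{t,a},x'_{t,a})$ is the pair of bits for step $t$ and term $a$, and a zeroth power is $I$.

If index $i$ is an occurrence of the form $L$ in step $t$, put $\Lambda_i=e^{-t\tau K}Le^{t\tau K}$. This is again a linear form, because commutation with $K$ preserves linear forms. Then $O_x=\bigl(\prod_{i\in x}\Lambda_i\bigr)e^{-\beta K}$, with the product in increasing order. Define the skew-symmetric matrix $A$ by $A_{ij}=\langle\Lambda_i\Lambda_j\rangle$ for $i<j$. Wick's theorem gives $\tr O_x=Z_K\psi_A(x)$.

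The completion weights are also squared Pfaffians. Define a skew-symmetric $B$ by setting, for $i<j$, $B_{ij}=1$ if $\{i,j\}$ is one of the pairs and $B_{ij}=z$ otherwise.

\begin{lemma}\label{lem:pfaffian}
For even $x$, $F_B(x)=z^{\kappa(x)}$. Consequently, $B$ is $z^{-2}$-smooth and
\[
 \tr T^M=Z_K^2\,Z(A,B).
\]
\end{lemma}
\begin{proof}
In the exterior algebra, put $\eta_e=\theta_{2e-1}+\theta_{2e}$. Then
\[
 \sum_{i<j}B_{ij}\theta_i\theta_j=\sum_e\theta_{2e-1}\theta_{2e}+z\sum_{e<e'}\eta_e\eta_{e'} .
\]
A skew-symmetric matrix of even order with all upper entries equal to one has Pfaffian one, by expansion along the first row. The exponential of the displayed element is therefore
\[
 \prod_e(1+\theta_{2e-1}\theta_{2e})\sum_{S:\,|S|\text{ even}}z^{|S|/2}\prod_{e\in S}\eta_e .
\]
Since $\theta_{2e-1}\theta_{2e}\eta_e=0$, the monomial $\theta_x$ arises only when $S$ is the set of pairs broken by $x$. Its coefficient is $z^{\kappa(x)/2}$. Flipping two bits changes $\kappa$ by at most two, which gives smoothness. Taking the trace in~\eqref{eq:expansion} gives the last assertion.
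\end{proof}

\section{Counting and ground energies}\label{sec:counting}
\subsection{Annealing}\label{sec:anneal}
The sampler gives an approximation to the sum by the usual annealing reduction.

\begin{theorem}\label{thm:count}
Given $A$, a $Q$-smooth $B$, and $Q$, one can approximate $Z(A,B)$ within relative error $\varepsilon$ with probability at least $1-\delta$. The time is polynomial in the input length, $Q$, $\varepsilon^{-1}$, and $\log(1/\delta)$.
\end{theorem}
\begin{proof}
Put $b=1-1/(2n)$ and $Z^{(k)}=Z(b^kA,B)=\sum_xb^{k|x|}w(x)$. Scaling $A$ does not affect the smoothness of $B$. Let $k_*\ge1$ be least with $b^{k_*}n^3\alpha^2\le\varepsilon/8$. Then $k_*=O(n\log(n\alpha/\varepsilon))$ and
\[
 1\le Z^{(k_*)}\le(1+b^{k_*}n^2\alpha^2)^n\le e^{\varepsilon/8}.
\]
The ratio $\rho_k=Z^{(k+1)}/Z^{(k)}$ is the mean of $b^{|x|}\in[1/2,1]$ under the law~\eqref{eq:weights} for $(b^kA,B)$.

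Set $\xi=\varepsilon/(32k_*)$. For each $k<k_*$, let $\widehat\rho_k$ be the average of $b^{|x|}$ over at least $\xi^{-2}\log(2k_*/\delta)$ independent samples from Theorem~\ref{thm:sampler}. The bias is at most $\xi$. By Hoeffding's inequality and a union bound, with probability at least $1-\delta$ all estimates satisfy $|\widehat\rho_k-\rho_k|\le2\xi$. Both numbers are at least $1/2$, so their logarithms then differ by at most $4\xi$. Thus $\prod_k\widehat\rho_k^{\,-1}$ is within a factor $e^{\varepsilon/4}$ of $Z^{(0)}=Z(A,B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:inflation} and~\ref{lem:pfaffian}, $Z_K^2Z(A,B)$ approximates $Z_\beta$ within relative error $\varepsilon/8$. Appendix~\ref{app:precision} computes a rational approximation to $Z_K^2$ and a rational matrix replacing $A$, each at a cost of relative error $\varepsilon/8$. Apply Theorem~\ref{thm:count} with error $\varepsilon/8$ and $Q=z^{-2}$. The four errors combine to less than $\varepsilon$. By~\eqref{eq:parameters}, both $n$ and $Q$ are polynomial in $r$, $\beta J$, and $\varepsilon^{-1}$.
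\end{proof}

\subsection{The three models}
Adding a real scalar to $K$ multiplies $Z_\beta$ by a known factor, so we allow such scalars here.

For (i), the two factors of $\mathcal F\otimes\mathcal F$ hold the two spins. The operators $c_j$ are real matrices in the occupation basis. Take $K=\sum_{j,l}t^\up_{jl}c_j^\dagger c_l$, $u_j=-U_j/4$, and $V_j=2n_j-I$, which is $i$ times a product of two Majorana operators. This gives~\eqref{eq:H}.

For (ii), let $s_j=1$ on one side of the bipartition and $s_j=-1$ on the other. The particle--hole transformation $c_{j\dn}\mapsto s_jc_{j\dn}^\dagger$ is implemented by a unitary. It replaces $t^\dn$ by its complex conjugate and $U_j$ by $-U_j$, reducing (ii) to (i).

For (iii), we may assume that there are $2N$ sites, since adding an isolated site doubles $Z_\beta$. Let $\Gamma$ be the parity operator on $\mathcal F$, a Hermitian involution anticommuting with every $\gamma_j$. With $s_j$ as above, the operators $\chi_j=\gamma_j\otimes I$ and $\zeta_j=s_j\Gamma\otimes\overline{\gamma_j}$ are $4N$ Majorana operators on a space of dimension $2^{2N}$. Up to a unitary, we may therefore take $c_j=(\chi_j+i\zeta_j)/2$ when $s_j=1$ and $c_l=i(\chi_l+i\zeta_l)/2$ when $s_l=-1$. For such an edge $jl$, put $V=i\gamma_j\gamma_l$. Then $i\chi_j\chi_l=V\otimes I$ and $i\zeta_j\zeta_l=I\otimes\overline V$, so
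\[
 c_j^\dagger c_l+c_l^\dagger c_j=\tfrac12\bigl(V\otimes I+I\otimes\overline V\bigr),\qquad
 (n_j-\tfrac12)(n_l-\tfrac12)=-\tfrac14V\otimes\overline V .
\]
This again gives~\eqref{eq:H}.

For any $H$ in~\eqref{eq:H} with ground energy $E$, we have $e^{-\beta E}\le Z_\beta\le4^Ne^{-\beta E}$. Take $\beta=(2N+1)/\varepsilon$ and compute $\widehat Z$ within a factor of two. Then $|E+\beta^{-1}\log\widehat Z|<\varepsilon$. This proves Corollary~\ref{cor:models} apart from its last sentence.

\subsection{Fixed particle number}
In model (i) on $N$ sites, let $E_{k,l}$ be the least energy with $k$ up spins and $l$ down spins, and put $E_k=E_{k,k}$. A chemical potential gives access only to the convex envelope of these energies. The balanced bases show that nothing is lost. The first inequality below is the familiar consequence of reflection positivity, compare~\cite{Lieb}.

\begin{lemma}\label{lem:convex}
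We have $2E_{k,l}\ge E_k+E_l$, and $2E_k\le E_{k-1}+E_{k+1}$ for $0<k<N$.
\end{lemma}
\begin{proof}
Keep only the terms $x=\hat y$ in~\eqref{eq:expansion}. By the Lie product formula, $\sum_y\dbl{O_{\hat y}}$ tends to $e^{-\beta H}$ as $M\to\infty$. Each $O_{\hat y}$ preserves particle number. Write $\tr_k$ for the trace on the $k$-particle space. The trace of the sum on the sector $(k,l)$ is $\sum_y\tr_kO_{\hat y}\;\overline{\tr_lO_{\hat y}}$. Apply Cauchy--Schwarz, and let $M$ and then $\beta$ tend to infinity. This gives the first inequality.

For the second, choose $v_1,\ldots,v_{k+1}\in\mathbb C^N$ and write $v_S=\bigwedge_{j\in S}v_j\in\mathcal F$. Put
\[
 p_{S,S'}(y)=\langle v_S,O_{\hat y}v_{S'}\rangle,\qquad
 S_-=[k-1],\quad S_1=[k],\quad S_2=S_-\cup\{k+1\},\quad S_+=[k+1].
\]
Abbreviate $p_\pm=p_{S_\pm,S_\pm}$ and $p_{ij}=p_{S_i,S_j}$. For a product function $\omega$, the operator $\sum_y\omega(y)O_{\hat y}$ is a product of factors $e^{-\tau K}$ and $\lambda(I-n_j)+\lambda'n_j$. If every $\lambda$ is nonzero, it is a scalar times the operator induced on the exterior algebra by one $N\times N$ matrix. Up to this scalar, the numbers $\omega[p_{S,S'}]$ are then minors of a single matrix. The Desnanot--Jacobi identity gives
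\[
 \omega[p_+]\,\omega[p_-]=\omega[p_{11}]\,\omega[p_{22}]-\omega[p_{12}]\,\omega[p_{21}],
\]
and continuity extends this to every product function. If $p_+$ and $p_-$ are nonzero, apply Lemma~\ref{lem:basis} to their normalizations and sum absolute values over the basis. We obtain
\begin{equation}\label{eq:fourpoint}
 \norm{p_+}\norm{p_-}\le\norm{p_{11}}\norm{p_{22}}+\norm{p_{12}}\norm{p_{21}},
\end{equation}
which is trivial otherwise.

As $M\to\infty$, $\norm{p_{S,S'}}^2$ tends to $\langle v_S\otimes\overline{v_S},\,e^{-\beta H}(v_{S'}\otimes\overline{v_{S'}})\rangle$. The limit of the right side of~\eqref{eq:fourpoint} is thus $O(e^{-\beta E_k})$. As the $v_j$ vary, the vectors $v_S\otimes\overline{v_S}$ span the sector $(|S|,|S|)$, since a polynomial in the $v_j$ and $\overline{v_j}$ that vanishes identically has zero coefficients. For generic $v_j$, both vectors $v_{S_\pm}\otimes\overline{v_{S_\pm}}$ therefore overlap the ground spaces of their sectors. The limit of the left side is then at least a positive constant times $e^{-\beta(E_{k-1}+E_{k+1})/2}$. Let $\beta\to\infty$.
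\end{proof}

Subtracting $\mu\sum_j(n_{j\up}+n_{j\dn})$ from $H$ gives another model of type (i). By the first inequality, its ground energy is $E(\mu)=\min_l(E_l-2\mu l)$. Let $\mu_*\ge\norm H$ be the sum of the absolute values of the coefficients of $H$. By the second inequality and $|E_{l+1}-E_l|\le2\mu_*$,
\[
 E_k=\max_{|\mu|\le\mu_*}\bigl(E(\mu)+2\mu k\bigr).
\]
The function being maximized is $2N$-Lipschitz. Estimating $E(\mu)$ within $\varepsilon/2$ on a grid of spacing $\varepsilon/(4N)$ therefore gives $E_k$ within $\varepsilon$. This completes the proof of Corollary~\ref{cor:models}.

\appendix
\section{Finite precision}\label{app:precision}
\subsection{Simulation of the chain}
For rational input, the Pfaffians can be computed exactly by elimination, so all transition probabilities are rationals of polynomial length. Each step makes two choices, each among at most $n$ options. Implement a choice by locating a random $p$-bit fraction among the half-open cumulative intervals. This never selects an option of probability zero, and it has total variation error at most $n2^{-p}$. For a run of $s$ steps, taking $2^p\ge4ns/\xi$ bounds the total error by $\xi/2$.

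\subsection{The free-fermion data}
The Majorana relations give $[K,\gamma_q]=\sum_pih_{pq}\gamma_p$. If a linear form $L$ has coefficient vector $v$, then $e^{-sK}Le^{sK}$ has coefficient vector $e^{-ish}v$. Bringing $h$ into $2\times2$ blocks by an orthogonal change of the $\gamma_p$ gives
\[
 \langle\gamma_p\gamma_q\rangle=\bigl(I+\tanh(i\beta h/2)\bigr)_{pq},\qquad
 Z_K^2=\det\bigl(2\cosh(i\beta h/2)\bigr)\ge1 .
\]
The matrix $ih$ is Hermitian with norm at most $J$. Taylor series therefore compute these exponentials to $p$ bits in time polynomial in the input length, $\beta J$, and $p$. The only inverse needed is that of $I+e^{i\beta h}$, whose eigenvalues are at least one. Hence $Z_K^2$ and all entries of $A$ can be computed to $p$ bits in polynomial time. These formulas also give a bound $\alpha\ge1$ on the entries of $A$ with $\log\alpha$ polynomial.

Let $\widetilde A$ be a rational skew-symmetric matrix whose entries are within $2^{-p}$ of those of $A$. Expanding each determinant gives
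\[
 |F_A(x)-F_{\widetilde A}(x)|\le n!\,n\,(\alpha+1)^n2^{-p}.
\]
There are $2^n$ vectors $x$, and $F_B\le1\le Z(A,B)$. A polynomial value of $p$ thus makes $Z(\widetilde A,B)$ agree with $Z(A,B)$ within relative error $\varepsilon/8$. Theorem~\ref{thm:poincare} holds for every first matrix, so rounding does not affect the mixing bound.

\end{document}
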